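# Vector fields on affine quadrics over an arbitrary field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which smooth affine quadrics $q=1$ over a field of characteristic $\ne2$ carry a nowhere vanishing vector field, and which are parallelizable. We assume neither a rational point nor a perfect field. We also compute the maximal number of independent vector fields in all dimensions $n\not\equiv3\pmod4$, in characteristic $0$ for all $n\not\equiv7\pmod8$, and for spheres for all $n\not\equiv15\pmod{16}$.

## 1. Results

Throughout, $k$ is a field of characteristic $\neq2$, and $(V,q)$ is a nondegenerate quadratic space of dimension $N=n+1\ge3$. Put $X=\{q=1\}\subset V$. Let $\operatorname{span}X$ be the largest rank of a trivial direct summand of the tangent bundle $T_X$.

Let $\mathrm{Sn}(q)\subset k^\times$ be the group generated by products of two nonzero values of $q$. It is denoted $[D(q)^2]$ in [AL]. Consider the condition

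> **(S)** $-q(v)\in\mathrm{Sn}(q)$ for one, equivalently every, $v\in V$ with $q(v)\ne0$.

### Previous work

The following is known over perfect fields.

Ananyevskiy and Levine [AL] proved that, for even $n$, (S) is necessary for $\operatorname{span}X\ge1$, and is sufficient if $X(k)\neq\emptyset$. Müller [Mü] gave explicit formulas for the $2$-sphere.

The best previous results are those of Ananyevskiy and Fasel [AF].

* For even $n$, the span is $0$ or $n$. Condition (S) decides between the two when a certain degree map is injective, but it is not sufficient in general, already for $n=4$.
* For odd $n$, triviality of $T_X$ implies (S), provided the signed discriminant of $q$ is not a square. Conversely, (S) implies triviality when a certain norm map is injective.
* The cases $n\le3$ are settled completely.

They ask for a description of $\operatorname{span}X$ in terms of classical invariants of $q$.

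### New results

Put $\varphi=q\perp\langle-1\rangle$ on $V\oplus ke_0$. An element $g\in\mathrm{Spin}(\varphi)(k)$ is *R-trivial* if there is $g(t)\in\mathrm{Spin}(\varphi)(k(t))$, defined at $0$ and $1$, with $g(0)=1$ and $g(1)=g$. The correct replacement for (S) is

> **(R)** some R-trivial element of $\mathrm{Spin}(\varphi)(k)$ maps $e_0$ to $-e_0$.

Deleting the word "R-trivial" gives exactly (S), and the two conditions agree if $X(k)\ne\emptyset$ (Proposition 6).

**Theorem 1.** Let $2^\nu$ be the largest power of $2$ dividing $N$.

* (a) If (R) holds, then $T_X$ is trivial.
* (b) If (R) fails, then $\operatorname{span}X\le2^\nu-1$.
* (c) If (R) fails, then $T_X$ is trivial if and only if $N\in\{4,8\}$ and $q$ is similar to a Pfister form.

**Theorem 2.** If $\operatorname{char}k=0$, $4\mid N$ and $N\ge8$, then $\operatorname{span}X\ge3$ for every $q$.

**Corollary 3.** If (R) holds, then $\operatorname{span}X=n$. If (R) fails, then
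$$\operatorname{span}X=\begin{cases}0& n\text{ even},\\ 1& n\equiv1\pmod 4,\\ 3& n\equiv3\pmod8,\ n\ge11,\ \operatorname{char}k=0.\end{cases}$$

Let $S^n_k$ be the sphere $\sum x_i^2=1$. Let $s(k)\le\infty$ be the level of $k$, the least number of squares with sum $-1$.

**Corollary 4.** For $n\ge1$, the sphere $S^n_k$ is parallelizable if and only if $n\in\{1,3,7\}$ or $s(k)\le2n+1$. If $s(k)>2n+1$ and $16\nmid n+1$, then $\operatorname{span}S_k^n=2^\nu-1$.

The even case of Corollary 3 removes the rational point and perfectness hypotheses from the main theorem of [AL], and decides the alternative left open in [AF]. Theorem 1 also classifies parallelizable quadrics with no hypothesis on discriminants or norm maps. This includes the spheres of dimension $11,15,19,\dots$, to which the necessary condition of [AF] does not apply.

Part (b) is an analogue over every field of the Steenrod–Whitehead theorem [SW], and (c) is an analogue of the Bott–Milnor–Kervaire theorem. For non-parallelizable quadrics outside the listed cases, in particular spheres with $16\mid n+1$, we obtain bounds but not the exact span.

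The main new tool is Proposition 7. It combines the double point formula [Fu, §9.3] with the Hilbert square, in the spirit of Rost's proof of his degree formula. Section 5 is modelled on Milnor's use of Bott's divisibility theorem.

### Conventions

Let $Q=\{\varphi=0\}$ and $Y=\{q=0\}$ be the projective quadrics, so that $X=Q\setminus Y$. Let $x$ be the tautological column of coordinates on $X$. Then $V\otimes\mathcal O_X=T_X\oplus\mathcal O_Xx$.

Hence $\operatorname{span}X\ge r$ if and only if $x$ is the first column of an $N\times(r+1)$ matrix over $k[X]$ that has rank $r+1$ at every point. When this holds for $r=n$, we call $x$ *completable*.

## 2. The obstruction class

We write $H^i(-,K_j)$ for Milnor $K$-cohomology and use the formalism of [Ro2]. For a variety $S$ put
$$A(S)=\operatorname{coker}\Big(\bigoplus_{y\in S_{(1)}}K_2(k(y))\to\bigoplus_{y\in S_{(0)}}k(y)^\times\Big).$$
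Then $A(X)=H^n(X,K_N)$, and $A(Y)\to A(Q)\to A(X)\to0$ is exact.

A proper morphism $f:W\to X$ and a unit $u$ on $W$ define a homomorphism
$$\Phi_u:\mathrm{CH}_0(W)\to A(X),\qquad \alpha\mapsto f_*(\{u\}\cdot\alpha).$$

**Lemma 5.** Let $L/k$ be a field extension. Every zero-cycle of even degree on $Q_L$ restricts to $0$ in $\mathrm{CH}_0(X_L)$. If $q_L$ is isotropic, then $\mathrm{CH}_0(X_L)=0$.

*Proof.* The degree is injective on $\mathrm{CH}_0(Q_L)$, by a theorem of Swan and Karpenko [EKM, §71]. The quadric $Y_L$ has a zero-cycle of degree $2$, and one of degree $1$ if $q_L$ is isotropic. ∎

The residue at the origin identifies $H^n(V\setminus0,K_N)$ with $\mathbb Z$. Let $\kappa$ be the generator, and put
$$\xi=\kappa|_X\in A(X).$$
This is the usual Milnor class of the unimodular column $x$; compare [Fa] and [AF].

Let $q(v)\ne0$. The class $\kappa$ is represented by the punctured line $\{uv\}$ with the unit $u$. This line meets $X$ transversally in $D_v=\operatorname{Spec}k[u]/(q(v)u^2-1)$. Therefore
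$$\xi=\Phi_u[D_v],\qquad 2\xi=\{q(v)^{-1}\}\cdot[D_v]=0,\tag{1}$$
where the last equality is Lemma 5.

For a nondegenerate form $\psi$, let $Q_\psi$ be its projective quadric and $S\Gamma(\psi)$ the group of $k$-points of its special Clifford group. We use the following result.

**Theorem** (Rost [Ro1]; Chernousov–Merkurjev [CM, §6]). *There are homomorphisms $\omega:S\Gamma(\psi)\to A(Q_\psi)$, compatible with inclusions of subforms, whose composite with the norm $A(Q_\psi)\to k^\times$ is the spinor norm. For binary $\psi$, the map $\omega$ is the identification of $S\Gamma(\psi)=C_0(\psi)^\times$ with $A(Q_\psi)$ given by $Q_\psi\cong\operatorname{Spec}C_0(\psi)$. For $\dim\psi\ge3$, it is surjective, and its kernel consists of the R-trivial elements of $\mathrm{Spin}(\psi)(k)$.*

**Proposition 6.**

1. (R) holds if and only if $\xi=0$.
2. (S) holds if and only if some element of $\mathrm{Spin}(\varphi)(k)$ maps $e_0$ to $-e_0$.
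3. If $X(k)\neq\emptyset$, then (R) and (S) are equivalent. In particular, (R) holds if $q$ is isotropic.

*Proof.* Fix $v$ with $q(v)\neq0$. The stabilizer of $e_0$ in $S\Gamma(\varphi)$ is $S\Gamma(q)$. So the elements mapping $e_0$ to $-e_0$ form the coset $e_0v\cdot S\Gamma(q)$. Their spinor norms form the coset $-q(v)\,\mathrm{Sn}(q)$. This proves (2).

The quadric of the plane spanned by $e_0$ and $v$ is $D_v$, and $(e_0v)^2=q(v)=u^{-2}$. Thus $\omega(e_0v)$ is the class of $D_v$ with the unit $\pm u^{-1}$. By Lemma 5 and (1), its restriction to $X$ is $\xi$.

Since $\omega(S\Gamma(q))$ is the image of $A(Y)$, we have $\xi=0$ if and only if $e_0v\cdot S\Gamma(q)$ meets $\ker\omega$. This is condition (R), which proves the first statement.

If $X(k)\neq\emptyset$, then $Q$ is rational, so the norm $A(Q)\to k^\times$ is injective. Then all of $\mathrm{Spin}(\varphi)(k)$ is R-trivial. Finally, if $q$ is isotropic, then $X(k)\ne\emptyset$ and $\mathrm{Sn}(q)=k^\times$. ∎

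## 3. Proof of Theorem 1(a)

If $q$ is isotropic, write $q=x_1x_2+q'(x_3,\dots,x_N)$. Then $x_2,\dots,x_N$ generate the unit ideal, so $x$ is completable. We may therefore assume that $q$ is anisotropic, and hence that $k$ is infinite.

Until Step 3, assume also that $k$ is perfect. We use two known facts.

**(M1)** A morphism $y:S\to\mathbb A^N\setminus0$ from a smooth variety has a class $[y]\in H^n(S,K^{MW}_N)$. It is natural in $S$ and vanishes for constant $y$. If $S$ is affine of dimension $n\ge2$ and $[y]=0$, then $y$ is completable.

For $n\geq 3$ see [Fa, §4]. For all $n\ge2$ it follows by obstruction theory from two results. The first nonzero $\mathbb A^1$-homotopy sheaf of $\mathbb A^N\setminus0$ is $\pi_n=K_N^{MW}$ [Mo], and vector bundles on smooth affine varieties are classified by $\mathbb A^1$-homotopy classes [AHW].

**(M2)** If $L/k$ is finite and $X(L)\ne\emptyset$, the quadratic degree gives $\widetilde{\mathrm{CH}}{}^n(X_L)\cong\mathrm{GW}(L)/J$, where $J$ is the image of $\widetilde{\mathrm{CH}}_0(Y_L)$. The ideal $J$ contains the hyperbolic plane, and equals $\mathrm{GW}(L)$ if $q_L$ is isotropic [AL, §2].

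**Step 1: a rational curve.** Take $g(t)$ with $g(0)=1$ and $g(1)e_0=-e_0$. Write $g(t)e_0=ce_0+b$ with $c\in k(t)$ and $b\in V\otimes k(t)$. Then
$$q(b)=c^2-1,\qquad c(0)=1,\qquad b(0)=0,\qquad c(1)=-1.$$

The vector $z=g(t)e_0+e_0$ has $\varphi(z)=-2(1+c)$. The product of reflections $\tau_z\tau_{e_0}$ maps $e_0$ to $g(t)e_0$. Hence $g(t)^{-1}\tau_z\tau_{e_0}$ lies in $\mathrm{SO}(q)(k(t))$. Taking its spinor norm gives $2(1+c)\in\mathrm{Sn}(q_{k(t)})$.

Write $b/(1+c)=w/f$, where $f\in k[t]$ and $w\in V[t]$ have no common factor. We may take $f(0)=1$, and then $w(0)=0$. The function $q(w)/f^2=(c-1)/(c+1)$ has a pole at $1$. So $f(1)=0$ and $w(1)\ne0$. Put
$$F=f^2-q(w)=\frac{2f^2}{1+c}\in\mathrm{Sn}(q_{k(t)}).$$

Let $p\in\mathbb A^1$ be a closed point. If $q_{k(p)}$ is anisotropic, every nonzero value of $q_{k(t)}$ has even valuation at $p$. Consequently
$$v_p(F)\text{ is even, or }q_{k(p)}\text{ is isotropic.}\tag{2}$$

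**Step 2: a homotopy with removable zeros.** Consider the column $y=fx-w$ on $X\times\mathbb A^1$. It equals $x$ at $t=0$ and is a nonzero constant at $t=1$.

On its zero scheme $Z$, the function $f$ is invertible and $x=w/f$. So the projection to $\mathbb A^1$ identifies $Z$ with $\operatorname{Spec}k[t,1/f]/(F)$. Let $U\subset\mathbb A^1$ be the complement of this finite scheme. It contains $0$ and $1$. We have the localization sequence
$$H^n(X\times\mathbb A^1,K^{MW}_N)\to H^n(X\times U,K_N^{MW})\xrightarrow{\ \partial\ }\bigoplus_{p\notin U}\widetilde{\mathrm{CH}}{}^n(X_{k(p)}).$$

The $p$-component of $\partial[y]$ is supported at the point of $Z$ over $p$, which is a rational point of $X_{k(p)}$. Its coefficient is the local degree of $y$ at that point.

There $Z$ is curvilinear of length $m=v_p(F)$. So $y$ differs by an invertible matrix over the local ring from $(y_1,\dots,y_n,y_N^m)$, for suitable regular parameters $y_i$. The local degree is therefore a rank one form times $\sum_{i=0}^{m-1}\langle(-1)^i\rangle$. This is hyperbolic when $m$ is even.

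By (2) and (M2), $\partial[y]=0$. Thus $[y]$ extends to $X\times\mathbb A^1$. By homotopy invariance its values at $0$ and $1$ agree, so $[x]=0$. By (M1), $x$ is completable.

**Step 3: imperfect fields.** Write $q=\sum a_ix_i^2$. Condition (R) persists over the perfect closure of $k$, so $x$ is completable there. Raise every entry of a completing matrix to the power $m$, where $m$ is a large power of the characteristic. This shows that $(x_1^m,\dots,x_N^m)$ is completable over $k[X]$.

By Vaserstein [Va], unimodular columns $(a^m,b,\dots)$ and $(a,b^m,\dots)$ of length at least $3$ are elementarily equivalent. So $(x_1^{m^N},x_2,\dots,x_N)$ is completable.

Now $m$ is odd, and $x_1^2\equiv a_1^{-1}$ modulo $(x_2,\dots,x_N)$. So this column is elementarily equivalent to $(\lambda x_1,x_2,\dots,x_N)$ for some $\lambda\in k^\times$. Hence $x$ is completable. ∎

## 4. Double points and the proof of Theorem 1(b)

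For a section $\sigma$ of a rank $m$ bundle $\mathcal F$ on a scheme $S$, let
$$e(\mathcal F,\sigma):\mathrm{CH}_i(S)\to\mathrm{CH}_{i-m}(Z(\sigma))$$
be the localized top Chern class. These operators commute with each other, with proper push-forward and with flat pull-back. They are multiplicative in short exact sequences [Fu, Ch. 6 and §14.1].

Suppose $S$ is equidimensional and $\sigma$ vanishes on an effective Cartier divisor $E$. Let $\sigma'$ be the induced section of $\mathcal F(-E)$. The residual formula [Fu, Example 14.1.4] reads
$$e(\mathcal F,\sigma)[S]=e(\mathcal F(-E),\sigma')[S]+\sum_{i\ge1}c_{m-i}(\mathcal F)\,c_1(\mathcal O(-E))^{i-1}\cap[E].\tag{3}$$

**Proposition 7.** Let $P$ be a smooth quasi-projective variety of dimension $d$, with a morphism $f:P\to X$ and a unit $u$. Let $r\ge1$, and let $s$ be a section of a bundle $\mathcal E$ of rank $d-r$. Suppose the zero scheme $W$ of $s$ has dimension at most $r$ and is proper over $X$. Then
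$$\Phi_u\big(c_r(\mathcal E-T_P)\cap[W]\big)=0.$$

*Proof.* The section $s$ is regular, so $e(\mathcal E,s)[P]=[W]$.

The closed subset $f(W)$ of the affine variety $X$ has dimension at most $r\le2r-1$. By Noether normalization there are $g_1,\dots,g_{2r-1}\in k[X]$, possibly some zero, that define a finite map $f(W)\to\mathbb A^{2r-1}$. Put
$$g=(g_1,\dots,g_{2r-1},u):P\to\mathbb A^{2r}.$$
Then $g|_W$ is proper. Hence $\Gamma=W\times_{\mathbb A^{2r}}W$ is proper over $W$.

*The double point cycle.* Let $B$ be the blow-up of $P\times P$ along the diagonal. Let $E$ be the exceptional divisor, and $p_1,p_2:B\to P$ the projections, which are smooth. Let $\pi:B\to H$ be the quotient by the involution exchanging the factors.

The fixed locus is the smooth divisor $E$ and the characteristic is not $2$. So $H$ is smooth and $\pi$ is flat of degree $2$. The anti-invariant functions form a line bundle $\mathcal L$ on $H$, with $\pi^*\mathcal L=\mathcal O(-E)$. Thus $gp_2-gp_1$ defines a section $\delta$ of $\mathcal L^{\oplus2r}$.

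The bundle $\mathcal E^{[2]}=\pi_*p_1^*\mathcal E$ has a section $s^{[2]}$ induced by $s$. Its pull-back $\pi^*\mathcal E^{[2]}$ consists of the pairs in $p_1^*\mathcal E\oplus p_2^*\mathcal E$ that agree on $E$, and $\pi^*s^{[2]}=(p_1^*s,p_2^*s)$. So there is an exact sequence
$$0\to p_2^*\mathcal E(-E)\to\pi^*\mathcal E^{[2]}\to p_1^*\mathcal E\to0.\tag{4}$$

The bundle $\mathcal E^{[2]}\oplus\mathcal L^{\oplus2r}$ has rank $2d=\dim H$. Let $Z'\subset H$ be the zero scheme of $(s^{[2]},\delta)$, and let $\zeta'\in\mathrm{CH}_0(Z')$ be its localized top Chern class. Put $Z=\pi^{-1}(Z')$ and $\zeta=\pi^*\zeta'$. The scheme $Z$ is proper over $\Gamma$, so $p_{1*}\zeta\in\mathrm{CH}_0(W)$ is defined.

*Claim 1: $\Phi_u(p_{1*}\zeta)=0$.*

On $Z$ we have $up_1=up_2$. So there $up_1=(up_1+up_2)/2$, which is pulled back from $H$.

Let $y\in Z'$ be a closed point with residue field $L$. Then $\pi^{-1}(y)$ is an $L$-scheme of degree $2$, on which $up_1$ is a constant $\lambda\in L^\times$. It pushes forward to a zero-cycle $\alpha$ of degree $2$ on $X_L$. The class $\Phi_u(p_{1*}\pi^*[y])$ is the push-forward of $\{\lambda\}\cdot\alpha$ along $X_L\to X$. It vanishes by Lemma 5.

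*Claim 2: $p_{1*}\zeta=-c_r(\mathcal E-T_P)\cap[W]$.*

On $W\times P$ consider the bundle $\mathcal F=p_2^*\mathcal E\oplus\mathcal O^{2r}$, of rank $d+r$, and its section
$$\sigma(w,y)=\big(s(y),\,g(y)-g(w)\big).$$
The zero scheme of $\sigma$ is $\Gamma$. Pull $\sigma$ back to $B_W=p_1^{-1}(W)$. There it vanishes on the Cartier divisor $E_W=\mathbb P(T_P|_W)$.

We have $e(p_1^*\mathcal E,p_1^*s)[B]=[B_W]$. So (4) and multiplicativity give $\zeta=e(\mathcal F(-E),\sigma')[B_W]$.

Apply (3) on $B_W$ and push forward to $W$. All supports lie over $\Gamma$, so they are proper over $W$. Since $\mathcal O(-E)$ restricts to $\mathcal O(1)$ on $E_W$, the sum in (3) becomes
$$\sum_ic_{d+r-i}(\mathcal E)\,c_{i-d}(-T_P)\cap[W]=c_r(\mathcal E-T_P)\cap[W].$$

It remains to show that the left side of (3) pushes forward to $0$. The class $[B_W]$ pushes forward to $[W\times P]$. So the image of the left side in $\mathrm{CH}_0(\Gamma)$ is
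$$e(\mathcal F,\sigma)[W\times P]=e\big(\mathcal O^{2r},g(y)-g(w)\big)[W\times W].$$
Push this forward along the proper map $1\times g:W\times W\to W\times\mathbb A^{2r}$. Writing $a$ for the coordinate on $\mathbb A^{2r}$, we obtain
$$e\big(\mathcal O^{2r},a-g(w)\big)\big([W]\times g_*[W]\big)\in\mathrm{CH}_0(W).$$
This vanishes because $g_*[W]\in\mathrm{CH}_r(\mathbb A^{2r})=0$.

The two claims prove the proposition. ∎

**Proposition 8.** If $\operatorname{span}X\ge r\ge1$, then $\binom{N-r-1}{r}\,\xi=0$.

*Proof.* By Proposition 6 we may assume that $q$ is anisotropic, so $k$ is infinite. Let $M$ be an $N\times(r+1)$ matrix over $k[X]$ with first column $x$ and of rank $r+1$ everywhere. For a constant matrix $M_0$ of the same size, put
$$P=X\times\mathbb P^r\times\mathbb G_m,\qquad\mathcal E=\mathcal O(1)^N,\qquad s(x,z,u)=M(x)z-uM_0z.$$
Here $\dim P=N+r$.

At each point of $P$, the equation $s=0$ imposes $N$ independent affine-linear conditions on $M_0$. So for general $M_0$ the zero scheme $W$ has dimension at most $r$. Choose such an $M_0$ over $k$, of rank $r+1$, and let $v$ be its first column.

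Both $M$ and $M_0$ are everywhere injective. So the homogenized equation has no solutions with $u=0$ or $u=\infty$. Thus $W$ is closed in $X\times\mathbb P^r\times\mathbb P^1$, and hence proper over $X$.

Let $h=c_1(\mathcal O(1))$. Since $T_X$ is stably trivial, $c(\mathcal E-T_P)=(1+h)^{N-r-1}$.

Cutting $P$ by $z_1=\dots=z_r=0$ leaves $X\times\mathbb G_m$. On it $s=x-uv$, with zero scheme $D_v$. Therefore $h^r\cap[W]=[D_v]$. Now apply Proposition 7 and (1). ∎

*Proof of Theorem 1(b).* If $N=2^\nu$ there is nothing to prove. Otherwise put $r=2^\nu$. Then $N-r$ is a positive multiple of $2r$, so the last $\nu+1$ binary digits of $N-r-1$ are all $1$. By Lucas' theorem, $\binom{N-r-1}{r}$ is odd.

If $\operatorname{span}X\ge r$, then Proposition 8 and $2\xi=0$ give $\xi=0$. So (R) holds. ∎

## 5. Proof of Theorem 1(c)

Suppose $N\in\{4,8\}$ and $q$ is similar to a Pfister form. Then $q$ is a scalar multiple of the norm of a quaternion or octonion algebra. Left multiplication by $x$ is an invertible matrix with first column $x$.

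Conversely, suppose $T_X$ is trivial and $\xi\ne0$. By part (b), $N=2^\nu\ge4$. We shall prove:

> $(*)$ $\det q$ is a square, and either $N=4$, or $N=8$ and the Clifford algebra $C(q)$ is split.

Such forms are classically known to be similar to Pfister forms [La].

We may pass to the perfect closure of $k$. Indeed, its finite subextensions have odd degree. So $\xi$ stays nonzero, by a transfer argument and $2\xi=0$, and $(*)$ descends to $k$.

### Chern classes

For smooth $S$ there is a natural Chern class homomorphism
$$c:K_1(S)\to H^{2N-1}(S,\mathbb Z(N))=H^n(S,K_N)$$
with the following standard properties [Gi, Pu, Wi].

* **(C1)** Under the boundary maps of localization sequences, $c$ corresponds, up to sign, to the class $c_N$ on $K_0$ with supports.
* **(C2)** If $M\in\mathrm{GL}_N(\mathcal O(S))$ has first column $y$, then $c(M)=\pm y^*\kappa$.
* **(C3)** For a unit $\lambda$ and a bundle $\mathcal E$, we have $c(\lambda\cdot[\mathcal E])=\pm\{\lambda\}\,s_n(\mathcal E)$. Here $s_n$ is the sum of the $n$-th powers of the Chern roots.

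By (C2), $c$ is nonzero on $K_1(X)$.

### Swan's theorem

For a smooth projective quadric $Q_\psi$ of dimension $d$, let $\mathcal U_\psi$ be the cokernel of left Clifford multiplication
$$\mathcal O(-1)\otimes C_1(\psi)\to\mathcal O\otimes C_0(\psi).$$
It is a vector bundle with a right action of $C_0(\psi)$, and $[\mathcal U_\psi]+[\mathcal U_\psi(-1)]=\dim C_0(\psi)$ in $K_0$.

Swan [Sw] proved that tensoring with $d$ suitable line bundles $\mathcal O(i)$ and with $\mathcal U_\psi$ gives an isomorphism
$$K_*(k)^d\oplus K_*(C_0(\psi))\cong K_*(Q_\psi).$$

### Step 1: $c$ vanishes on the image of $K_1(Q)\to K_1(X)$

Put $\mathcal U=\mathcal U_\varphi$ and $C=C_0(\varphi)$, a central simple algebra of degree $2^{N/2}$. The group $K_1(Q)$ is generated by the classes $\lambda\cdot[\mathcal O(i)]$ and the classes $[\mathcal U,g]$ of the automorphisms given by $g\in C^\times$. The bundle $\mathcal O(1)$ is trivial on $X$, so (C3) disposes of the first kind.

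Let $G=\mathrm{GL}_1(C)$. Let $\theta\in H^n(Q\times G,K_N)$ be the Chern class of the universal automorphism of $\mathcal U$. Its push-forward to $G$ is a unit with value $1$ at the identity, so it equals $\mathrm{Nrd}^j$ for some integer $j$. Restricting to scalars and using (C3) gives
$$2^{N/2}j=\pm\deg s_n(\mathcal U).$$

Let $h$ be the hyperplane class, so $\deg h^n=2$. We have $\mathrm{ch}(\mathcal U)=2^N/(1+e^{-h})$. With $B_i$ the Bernoulli numbers,
$$\frac1{1+e^z}=\sum_{i\ge1}(1-2^i)B_i\frac{z^{i-1}}{i!}.$$
Since $s_n=n!\,\mathrm{ch}_n$, it follows that
$$j=\pm\,2^{N/2+1}(2^N-1)B_N/N.$$
By the von Staudt–Clausen theorem, $j$ has $2$-adic valuation $N/2-\nu$. Thus $j$ is even for $N\ge8$.

Fix $g\in C^\times$ and put $g_t=1+t(g-1)$. Let $U\subset\mathbb A^1$ be the open set where $g_t$ is invertible, and pull $\theta$ back to $Q\times U$. For a closed point $p\notin U$ with residue field $L$, the residue of this class lies in $\mathrm{CH}_0(Q_L)$ and has degree $\pm j\,v_p(\mathrm{Nrd}\,g_t)$.

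Suppose this degree is odd. Then $N=4$. Moreover $C_L$ is split, since valuations of reduced norms at $p$ are divisible by the index of $C_L$. The $5$-dimensional form $\varphi_L$ then has Witt index $2$, so $q_L$ is isotropic.

In every case, Lemma 5 shows that the residue restricts to $0$ on $X_L$. So the restriction of the class to $X\times U$ extends to $X\times\mathbb A^1$. Its values at $t=0$ and $t=1$ therefore agree, which gives $c([\mathcal U,g])|_X=0$.

### Step 2: the remaining generator

Consider the localization sequence
$$K_1(Q)\to K_1(X)\xrightarrow{\partial}K_0(Y)\xrightarrow{i_*}K_0(Q).$$
Since $c\ne0$ on $K_1(X)$, Step 1 shows that $\ker i_*\neq0$.

The sheaves $\mathcal O_Y(i)$, $0\le i\le N-2$, have linearly independent Hilbert polynomials. So the image of $i_*$ has rank at least $N-1$. By Swan's theorem, $K_0(Y)$ is free. Its rank is $N-1$ if $\det q$ is not a square, and $N$ otherwise. Hence $\det q$ is a square and $\ker i_*\cong\mathbb Z$.

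The simple $C(q)$-module is now the sum $S^+\oplus S^-$ of the two simple $C_0(q)$-modules. Each has dimension
$$m=2^{N/2-1}\operatorname{ind}C(q),$$
a power of $2$. Clifford multiplication gives $m\times m$ matrices of linear forms $a:S^+\to S^-$ and $b:S^-\to S^+$, with $ab=ba=q$. Let $\beta=[a]\in K_1(X)$.

Let $\mathcal A$ and $\mathcal B$ be the cokernels of $a,b:\mathcal O(-1)^m\to\mathcal O^m$ on $\mathbb P(V)$. They are the sheaves $\mathcal U_q\otimes_{C_0(q)}S^\mp$ on $Y$, so they are two members of Swan's basis of $K_0(Y)$. There is an exact sequence
$$0\to\mathcal B(-1)\to\mathcal O_Y^m\to\mathcal A\to0.$$

The quadric $Q$ is the double cover $x_0^2=q$ of $\mathbb P(V)$. The cokernel of $a$ on $Q$ is the pull-back of $\mathcal A$. Multiplication by $x_0$ filters it with quotients $\mathcal A$ and $\mathcal A(-1)$. In homogeneous coordinates $\beta=a/x_0$, so
$$\pm\partial\beta=[\mathcal A]+[\mathcal A(-1)]-m[\mathcal O_Y]=[\mathcal A(-1)]-[\mathcal B(-1)].$$

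This element of $K_0(Y)$ is primitive, so it generates $\ker i_*$. Thus $K_1(X)$ is generated by $\beta$ and the image of $K_1(Q)$. By Step 1, $c(\beta)\neq0$.

### Step 3: $m$ divides $N$

Let $\Sigma\subset V$ be the cone $q=0$, and let $\bar\Sigma\subset\mathbb P^N$ be its closure. The matrix $a$ defines a class $\tilde\beta\in K_1(V\setminus\Sigma)$ that extends $\beta$. Since $H^n(V,K_N)=0$, the boundary $\partial c(\tilde\beta)\in\mathrm{CH}_0(\Sigma)$ is nonzero.

The complex $a:\mathcal O(-1)^m\to\mathcal O^m$ on $\mathbb P^N$ is supported on $\bar\Sigma$, and its class restricts to $\pm\partial\tilde\beta$ on $V$. By (C1), $\partial c(\tilde\beta)$ is the restriction of a class $\gamma\in\mathrm{CH}_0(\bar\Sigma)$. Up to sign, $\deg\gamma$ is the coefficient of $h^N$ in
$$(1-h)^{\pm m}\equiv(1+h^m)^{\pm1}\pmod2.$$

Every point of $\bar\Sigma$ is joined to the vertex by a line over its residue field. So the degree is injective on $\mathrm{CH}_0(\bar\Sigma)$. Also $\bar\Sigma\setminus\Sigma=Y$ has a zero-cycle of degree $2$. Hence classes of even degree restrict to $0$ on $\Sigma$.

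It follows that $\deg\gamma$ is odd, so $m$ divides $N$. Since $m=2^{N/2-1}\operatorname{ind}C(q)$, this forces $N=4$, or $N=8$ and $\operatorname{ind}C(q)=1$. This proves $(*)$. ∎

## 6. Proof of Theorem 2

Put $d=N-2\ge6$ and $U=\mathbb A^N\setminus0$. Consider the $\mathbb A^1$-fibre sequence, defined over $\mathbb Q$,
$$\mathbb A^d\setminus0\to\mathrm{Sp}_N/\mathrm{Sp}_{N-4}\to\mathrm{Sp}_N/\mathrm{Sp}_{N-2}\simeq U.$$
On the middle space, the quotient of $\mathcal O^N$ by the first column splits off $\mathcal O^3$. By [AHW], it suffices to lift $x:X\to U$ up to $\mathbb A^1$-homotopy.

The fibre is $(d-2)$-connected, $U$ is simply connected, and $\dim X=d+1$. So there are two obstructions, in degrees $n-1$ and $n$, with untwisted coefficients.

The first already vanishes for the identity of $U$, because $U\simeq S^n\wedge\mathbb G_m^{\wedge N}$ has no cohomology in degree $n-1$. For the resulting partial lift, the second obstruction is $x^*o$, where
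$$o\in H^n(U,\Pi)=\Pi_{-N}(k),\qquad\Pi=\pi_d^{\mathbb A^1}(\mathbb A^d\setminus0).$$
Up to sign, $o$ is the image of the identity of $U$ under the connecting map. It is defined over $\mathbb Q$.

In characteristic $0$, Asok, Bachmann and Hopkins [ABH, §7.2] prove that for $d\ge4$ there is an exact sequence of sheaves
$$0\to K^M_{d+2}/24\to\Pi\to\mathbf{GW}^d_{d+1}.$$
The $N$-fold contraction of the last sheaf is the Witt sheaf $\mathbf W^{-1}=0$. Hence $H^n(U,\Pi)=\mathbb Z/24$, generated by the image of $\kappa$.

Complex realization maps $\Pi_{-N}(\mathbb Q)$ to $\pi_{2d+2}(S^{2d-1})=\mathbb Z/24$. This map is onto, because the Hopf construction on $\mathrm{SL}_2$ realizes to the quaternionic Hopf map. So it is bijective.

It sends $o$ to the connecting class of the bundle of compact manifolds $\mathrm{Sp}(l)/\mathrm{Sp}(l-2)\to S^{4l-1}$, where $l=N/2$. That class is $l$ times a generator [Ja].

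Since $l$ is even, $o$ is the image of an even multiple of $\kappa$. So $x^*o$ is the image of an even multiple of $\xi$, and it vanishes by (1). ∎

## 7. Proofs of the corollaries

For odd $n$ and $q=\sum a_ix_i^2$, the vector field
$$(a_2x_2,-a_1x_1,\dots,a_Nx_N,-a_nx_n)$$
vanishes nowhere. Together with Theorems 1 and 2, this gives Corollary 3.

For Corollary 4, the same field settles $n=1$, so let $n\geq2$. The sphere has a rational point, so (R) is equivalent to $-1\in\mathrm{Sn}(q)$.

Choose $m$ with $2^{m-1}<N\le2^m$. The form $q$ is a Pfister neighbour, and $\mathrm{Sn}(q)$ is the group of nonzero sums of $2^m$ squares [AL, Lemma 3.15]. A finite level is a power of $2$. Hence
$$\text{(R)}\iff s(k)\le2^m\iff s(k)\le2n+1.$$
Theorem 1(a) and (c) now give the first assertion.

For $\nu\le3$, regard $k^N$ as a sum of copies of the composition algebra whose norm is the sum of $2^\nu$ squares. Multiplication by its imaginary units gives $2^\nu-1$ orthonormal vector fields. Theorem 1(b) gives the matching upper bound. ∎
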